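\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\RR{{\bf R}}
\def\ZZ{{\bf Z}}
\def\EE{{\bf E}}
\def\11{{\bf 1}}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\title{On the size of flow sparsifiers\\ in directed and undirected networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We apply the facility location form of multiflow duality,
due to Hirai and Koichi, to vertex sparsification.
We prove that every directed network with $k$ terminals
has a flow sparsifier of quality $1+\epsilon$
with at most $(2\beta)^{(C/\epsilon)^{k^2}}$ nodes.
Here $C$ is an absolute constant, and $\beta$ is the largest ratio
between the maximum flow values of a terminal pair in its two directions.
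The sparsifier can be computed in time polynomial in the input length and this bound.
Eulerian networks have $\beta=1$, and the same construction works for undirected networks.
This answers a question of Andoni, Gupta and Krauthgamer, with an explicit bound and an algorithm.
For unrestricted directed networks the answer is negative:
the size must grow at least linearly in $\beta$,
and the best quality attainable with size bounded in $k$ is $\Theta(k)$.
We also classify the commodity graphs for which every directed network
has sparsifiers of bounded size and quality close to one.
\end{abstract}

Keywords: multicommodity flows, directed metrics, facility locations, vertex sparsifiers

\section{Introduction}
Let $G=(VG,EG)$ be a directed graph with capacity $c:EG\to\RR_+$,
and let $S\subseteq VG$ be a set of $k\geq 2$ {\em terminals}.
We call $(G,S,c)$ a {\em network}, and usually write just $G$.
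A {\em multiflow} gives values $\lambda(P)\geq 0$ to the paths $P$ between distinct terminals
so that no edge carries more than its capacity.
Its {\em demand vector} lists, for each ordered pair $(s,t)$,
the total value of the paths from $s$ to $t$.
The demand vectors of all multiflows form a polytope ${\cal D}(G)$.
The same definitions apply to an {\em undirected network},
where the two directions of an edge share one capacity.
A network $H$ with the same terminals is a
{\em (flow) sparsifier} of $G$ of {\em quality} $q\geq 1$ if
\[
{\cal D}(G)\subseteq {\cal D}(H)\subseteq q\,{\cal D}(G).
\]
Its {\em size} is $|VH|$.
We are concerned with the following problem:
\begin{description}
\item[Sparsification problem:]
Given $G$ and $\epsilon>0$, construct a sparsifier of quality $1+\epsilon$
whose size is bounded in terms of $k$ and $\epsilon$ alone.
\end{description}

Some special demands are easy to preserve.
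Suppose, for instance, that all flow leaves a single terminal.
Then feasibility is determined by the minimum cuts between sets of terminals.
Hagerup, Katajainen, Nishimura and Ragde~\cite{HKNR98} observed that
these cuts survive a contraction of $G$ to $2^{2^k}$ nodes.
With several sources, cuts no longer determine feasibility, and the argument breaks down.

The aim of this paper is to solve the sparsification problem
(i) for Eulerian and undirected networks and (ii) for general directed networks.
Earlier work deals with undirected networks.
Following Moitra~\cite{Moitra09}, Leighton and Moitra~\cite{LM10}
obtained quality $O(\log k/\log\log k)$ with $VH=S$.
Chuzhoy~\cite{Chuzhoy12} obtained constant quality,
with size depending on the capacities at the terminals.
Andoni, Gupta and Krauthgamer~\cite{AGK14} posed the above problem,
noting that it was open even for constant quality,
and solved it when the non-terminal nodes form a stable set.
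Krauthgamer and Mosenzon~\cite{KM23} proved that quality exactly $1$
requires unbounded size for $k\geq 6$, and asked for any upper bound for quality $1+\epsilon$.
Using tight spans, Chen and Tan~\cite{CT24} obtained size $2^{{\rm poly}(1/\epsilon)}$ for $k\leq 5$.
They also showed that contraction, the usual way to build a sparsifier,
cannot solve the problem for $k=6$.
Further lower bounds for contraction were recently given by Chen, Tan and Yang~\cite{CTY26}.
We know of no published upper bound for $k\geq 6$.

Our starting point is the duality theory of Hirai and Koichi~\cite{HK11}.
They rewrite the dual of a weighted maximum multiflow problem as a
{\em facility location problem}, in which the nodes of $G$ are placed
in a directed metric space whose dimension does not depend on $G$.
If finitely many locations sufficed,
then merging the nodes at each location would give a small network with the same optimum.
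In general they do not suffice:
once the directed tight span has dimension two,
arbitrarily fine triangulations yield extreme metrics~\cite[Section~4]{HK11}.
We show that finitely many {\em random} locations do suffice,
provided that the two ends of each edge may be coupled separately from all other edges.
The resulting network is not a contraction of $G$,
which is how it avoids the lower bound of~\cite{CT24}.

To state the results, let $L(s,t)$ be the maximum flow value from $s$ to $t$, and put
\[
\beta:=\max_{L(s,t)>0}\frac{L(s,t)}{L(t,s)},\qquad
\sigma:=\max_{L(s,t)>0,\ L(s',t')>0}\frac{L(s,t)}{L(s',t')}.
\]
The {\em imbalance} $\beta$ may be infinite.
It equals $1$ for undirected networks, and for {\em Eulerian} networks,
in which the entering and leaving capacities agree at every node.
In Section~\ref{sec:duality} we construct a small network that
preserves the optimal values for a given finite family of weights (Theorem~\ref{thm:finite}).
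In Section~\ref{sec:sparse} we deduce that every network has a sparsifier
of quality $1+\epsilon$ and size at most $(2\kappa)^{(C/\epsilon)^{k^2}}$,
where $\kappa=\min\{\beta,\sigma\}$ (Theorem~\ref{thm:main}).
This solves case (i).
In Section~\ref{sec:unbounded} we show that the dependence on $\kappa$ cannot be removed.
Theorem~\ref{thm:unbounded} says that, for general directed networks,
sparsifiers of bounded size and quality close to $1$ exist
exactly when all commodities share a source or all share a sink.
When all pairs are commodities, the best quality lies between $\lfloor k/2\rfloor$ and $k$.
We do not claim that the doubly exponential dependence on $k$ in Theorem~\ref{thm:main} is optimal.

\paragraph{Notation.}
Let $\Pi$ be the set of ordered pairs of distinct terminals, and let $n:=|\Pi|=k(k-1)$.
A {\em weight} is a vector $\mu\in\RR_+^{\Pi}$.
The {\em ratio} of a nonzero weight is its largest entry divided by its smallest positive entry.
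We write $\11_A$ for the characteristic vector of a set $A$.
The operations $(\cdot)_+$, $|\cdot|$ and $\lfloor\cdot\rfloor$ act on vectors coordinatewise.
Parallel edges are allowed, and paths have no repeated nodes.
We assume that $L(s,t)>0$ for some pair; otherwise the edgeless network on $S$ is an exact sparsifier.

By a {\em metric} we mean a nonnegative function $d(x,y)$ with zero diagonal
that satisfies the triangle inequality.
It is required to be symmetric only when $G$ is undirected.
For an edge $e=xy$ we put $d(e):=d(x,y)$.
For edge lengths $\ell$, let $\ell(P)$ be the length of a path $P$,
and let $c\cdot\ell:=\sum_e c(e)\ell(e)$.
On $\RR^S$ we use the metric
\[
D(p,q):=\left\{\begin{array}{ll}
\|(q-p)_+\|_\infty & \mbox{if $G$ is directed},\\
\|q-p\|_\infty & \mbox{if $G$ is undirected}.
\end{array}\right.
\]
The first is the metric $D_\infty^+$ of~\cite{HK11}.
With these conventions, the proofs in Sections~\ref{sec:duality} and~\ref{sec:sparse}
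cover directed and undirected networks at once.

\section{Duality}\label{sec:duality}
For a weight $\mu$, the value of the $\mu$-weighted maximum multiflow problem is
\[
h_G(\mu):=\max\{\langle\mu,x\rangle\mid x\in{\cal D}(G)\}.
\]
This section is devoted to the following theorem.
\begin{Thm}\label{thm:finite}
Let $G$ be a network and let $0<\delta<1$.
Let ${\cal M}$ be a nonempty finite family of nonzero weights, each of ratio at most $R$.
Then there is a network $H$ with terminal set $S$ and at most
$k+(5k3^kR/\delta)^{k|{\cal M}|}$ nodes such that:
\begin{itemize}
\item[{\rm (1)}] ${\cal D}(G)\subseteq{\cal D}(H)$.
\item[{\rm (2)}] $(1-\delta)\,h_H(\mu)\leq h_G(\mu)$ for every $\mu\in{\cal M}$.
\item[{\rm (3)}] If $G$ is Eulerian or undirected, then so is $H$.
\end{itemize}
\end{Thm}

\subsection{Preliminary: weights, locations, and couplings}
\paragraph{A. Weights.}
The function $h_G$ is monotone, positively homogeneous and subadditive.
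For every $(s,t)\in\Pi$ it satisfies
\begin{equation}\label{eqn:hL}
\mu(s,t)L(s,t)\ \leq\ h_G(\mu)\ \leq \sum_{(s',t')\in\Pi}\mu(s',t')L(s',t').
\end{equation}
Demand polytopes are closed downward in $\RR_+^\Pi$.
Hence $H$ is a sparsifier of quality $q$ if and only if
${\cal D}(G)\subseteq{\cal D}(H)$ and $h_H(\mu)\leq q\,h_G(\mu)$ for all weights $\mu$.

\paragraph{B. Locations.}
Every multiflow $\lambda$ and all edge lengths $\ell\geq 0$ satisfy
\begin{equation}\label{eqn:weak}
\sum_P\lambda(P)\ell(P)\leq c\cdot\ell .
\end{equation}
Linear programming duality gives
\begin{equation}\label{eqn:LPD}
h_G(\mu)=\min\{c\cdot d\mid \mbox{$d$ is a metric on $VG$ with $d(s,t)\geq\mu(s,t)$ for $(s,t)\in\Pi$}\}.
\end{equation}
The next lemma is the part of the location form of (\ref{eqn:LPD})
that we need; compare \cite[Lemma~2.1]{HK11}.
\begin{Lem}\label{lem:location}
For every weight $\mu$ there is a map $\rho:VG\to[0,\|\mu\|_\infty]^S$ such that
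$\rho(t)(s)-\rho(s)(s)\geq\mu(s,t)$ for $(s,t)\in\Pi$, and
\[
\sum_{xy\in EG}c(xy)D(\rho(x),\rho(y))\leq h_G(\mu).
\]
\end{Lem}
\begin{proof}
Let $d$ attain the minimum in (\ref{eqn:LPD}), and put
$\rho(x)(s):=\min\{d(s,x),\|\mu\|_\infty\}$.
Then $\rho(s)(s)=0$ and $\rho(t)(s)\geq\mu(s,t)$.
The triangle inequality gives $D(\rho(x),\rho(y))\leq d(x,y)$.
\end{proof}

\paragraph{C. Couplings.}
A {\em coupling} of two probability distributions
is a joint distribution having them as its marginals.
All distributions on lattice points below have finite support.
Suppose that $\Gamma_i$ is a coupling of $\pi_{i-1}$ and $\pi_i$ for $i=1,\dots,j$.
Then there are random variables $Z_0,\dots,Z_j$
such that $(Z_{i-1},Z_i)$ has distribution $\Gamma_i$ for every $i$:
draw $Z_0$ from $\pi_0$, and draw $Z_i$ from $\Gamma_i$ conditioned on $Z_{i-1}$.
We refer to this as {\em chaining} the couplings.

\subsection{Random locations}
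Put $w:=3^k$.
The following lemma moves the location problem onto the lattice $\ZZ^S$
without increasing any expected length.
\begin{Lem}\label{lem:round}
There are probability distributions $\pi_p$ on $\ZZ^S$ $(p\in\RR^S)$
with the following properties:
\begin{itemize}
\item[{\rm (1)}] Every point $z$ in the support of $\pi_p$ satisfies $\|z-p\|_\infty\leq w$.
\item[{\rm (2)}] For all $p,q\in\RR^S$, some coupling $(X,Y)$ of $\pi_p$ and $\pi_q$
satisfies $\EE\, D(X,Y)\leq D(p,q)$.
\end{itemize}
\end{Lem}
We first derive Theorem~\ref{thm:finite} from this lemma, and prove the lemma afterwards.

\paragraph{Proof of Theorem~\ref{thm:finite}.}
Both sides of (2) are homogeneous in $\mu$.
So we may scale each $\mu\in{\cal M}$ to have smallest positive entry $2kw/\delta$.
Then $\|\mu\|_\infty\leq 2kwR/\delta$.
Let $\rho_\mu$ be the map of Lemma~\ref{lem:location} for $\mu$.
If $G$ is undirected, fix an arbitrary orientation of its edges for the construction.

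{\bf I.} We construct $H$.
Let $I$ be the set of integers in $[-w,\,2kwR/\delta+w]$, and let $B:=(I^S)^{\cal M}$.
We write a point of $B$ as $z=(z_\mu)_{\mu\in{\cal M}}$.
Since $|I|\leq 5kwR/\delta$, we have $|B|\leq(5k3^kR/\delta)^{k|{\cal M}|}$.

For a node $x$ of $G$, let $\hat\pi_x$ be the product over $\mu\in{\cal M}$
of the distributions $\pi_{\rho_\mu(x)}$.
It is supported on $B$ by Lemma~\ref{lem:round}~(1).
For an edge $e=xy$, let $\Gamma_e$ be the product over $\mu\in{\cal M}$
of the couplings of $\pi_{\rho_\mu(x)}$ and $\pi_{\rho_\mu(y)}$ given by Lemma~\ref{lem:round}~(2).
It is a coupling of $\hat\pi_x$ and $\hat\pi_y$.

The node set of $H$ is the disjoint union of $S$ and $B$.
There are two kinds of edges.
\begin{itemize}
\item For each ordered pair of distinct points $z,z'\in B$, there is an {\em inner edge} $zz'$ of capacity
\[
c_H(zz'):=\sum_{e\in EG}c(e)\Gamma_e(z,z').
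\]
\item For each $s\in S$ and each $z$ in the support of $\hat\pi_s$,
there are two {\em terminal edges} $sz$ and $zs$, each of capacity $\sum_{e\in EG}c(e)$.
\end{itemize}
If $G$ is undirected, we now forget the directions in $H$ and keep parallel edges.

Terminal edges come in opposite pairs.
So, at a node $z\in B$, the leaving capacity minus the entering capacity equals
\[
\sum_{xy\in EG}c(xy)\bigl(\hat\pi_x(z)-\hat\pi_y(z)\bigr).
\]
This vanishes when $G$ is Eulerian, and (3) follows.

{\bf II.} We prove (1).
Take a multiflow $\lambda$ in $G$, and a path $P$ from $s$ to $t$
with nodes $x_0,\dots,x_j$.
Chain the couplings of the edges of $P$,
transposing $\Gamma_e$ when an undirected edge $e$ is traversed backwards.
This gives random points $Z_0,\dots,Z_j\in B$, where $Z_i$ has distribution $\hat\pi_{x_i}$.
After consecutive repetitions are removed, $(s,Z_0,\dots,Z_j,t)$ is a walk in $H$.
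Spread the value $\lambda(P)$ over these walks in proportion to their probabilities.

The path $P$ then puts load $\lambda(P)\sum_{e\in P}\Gamma_e(z,z')$ on the inner edge $zz'$.
Summing over $P$ and using the capacity constraints of $G$,
we see that the total load on $zz'$ is at most $c_H(zz')$.
The load on a terminal edge is at most $\sum_P\lambda(P)\leq\sum_e c(e)$.
Shortening the walks to paths, we obtain a multiflow in $H$ with the same demand vector as $\lambda$.

{\bf III.} We prove (2).
Fix $\mu\in{\cal M}$.
Give each inner edge $zz'$ the length $\ell(zz'):=D(z_\mu,z'_\mu)$,
and give each terminal edge length zero.
By Lemma~\ref{lem:round}~(2) and Lemma~\ref{lem:location},
\begin{equation}\label{eqn:cost}
c_H\cdot\ell\leq\sum_{xy\in EG}c(xy)D(\rho_\mu(x),\rho_\mu(y))\leq h_G(\mu).
\end{equation}
Let $P$ be a path in $H$ from $s$ to $t$, where $\mu(s,t)>0$.
Let $s=u_0,u_1,\dots,u_j=t$ be the terminals on $P$, in order; note that $j<k$.
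Between $u_{i-1}$ and $u_i$, the path runs inside $B$
from a point $z$ in the support of $\hat\pi_{u_{i-1}}$
to a point $z'$ in the support of $\hat\pi_{u_i}$.
By Lemma~\ref{lem:round}~(1), this part has length at least
\[
z'_\mu(s)-z_\mu(s)\geq\rho_\mu(u_i)(s)-\rho_\mu(u_{i-1})(s)-2w.
\]
Summing over $i$ gives $\ell(P)\geq\mu(s,t)-2kw\geq(1-\delta)\mu(s,t)$.
Now (2) follows from (\ref{eqn:weak}), applied in $H$, and (\ref{eqn:cost}).
\qed

\paragraph{Proof of Lemma~\ref{lem:round}.}
Let $\Xi:=\{-1,0,1\}^S$, and let $U_\xi$ $(\xi\in\Xi)$
be independent random variables, uniform on $[0,1)$.
Define $\pi_p$ to be the distribution of
\[
X:=\Bigl\lfloor\, p+\sum_{\xi\in\Xi}U_\xi\,\xi\,\Bigr\rfloor .
\]
In a fixed coordinate, $3^{k-1}$ members of $\Xi$ have entry $1$ and $3^{k-1}$ have entry $-1$.
Hence $\|X-p\|_\infty\leq 3^{k-1}+1\leq w$, which is (1).

For (2), first suppose that $q=p+a\zeta$ with $\zeta\in\Xi$ and $0\leq a\leq 1$.
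Let $U'_\zeta$ be the fractional part of $U_\zeta-a$, and let $U'_\xi:=U_\xi$ for $\xi\neq\zeta$.
These variables are again independent and uniform.
So $Y:=\lfloor q+\sum_\xi U'_\xi\,\xi\rfloor$ has distribution $\pi_q$.
The number $a+U'_\zeta$ equals $U_\zeta$ if $U_\zeta\geq a$, and equals $U_\zeta+1$ otherwise.
Since $\zeta$ is an integer vector, $Y=X$ in the first case and $Y=X+\zeta$ in the second.
Therefore
\begin{equation}\label{eqn:step}
\EE\,D(X,Y)=a\,D(0,\zeta).
\end{equation}

Now let $p,q$ be arbitrary, and put $v:=q-p$.
For $\theta>0$ let
\[
\zeta_\theta:=\11_{\{s\,\mid\, v(s)>\theta\}}-\11_{\{s\,\mid\, v(s)<-\theta\}}\in\Xi .
\]
Then $v=\int_0^\infty\zeta_\theta\,d\theta$.
For either choice of $D$, the value $D(0,\zeta_\theta)$
is $1$ if $\theta<D(p,q)$ and is $0$ otherwise.
Moreover $\zeta_\theta$ is piecewise constant in $\theta$ and vanishes for large $\theta$.
Cutting the range of integration into short intervals, we obtain finite sums
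\[
v=\sum_{i=1}^j a_i\zeta^{i},\qquad D(p,q)=\sum_{i=1}^j a_iD(0,\zeta^{i})
\qquad(\zeta^{i}\in\Xi,\ 0\leq a_i\leq 1).
\]
Move from $p$ to $q$ by the steps $a_i\zeta^{i}$, and chain the couplings of these steps.
The triangle inequality and (\ref{eqn:step}) give $\EE\,D(Z_0,Z_j)\leq D(p,q)$.
\qed

\medskip
The probabilities $\pi_p(z)$ are values of a box spline,
and (\ref{eqn:step}) is a probabilistic form of the rule for differentiating a box spline~\cite{BHR93}.
Averaging of a similar kind underlies the almost extension theorem
for Lipschitz maps of Bourgain~\cite{Bourgain87} and Begun~\cite{Begun99}.
Assigning distributions to nodes and couplings to edges is familiar from metric labeling~\cite{CKNZ05}.
It was used for sparsifiers with $VH=S$ in~\cite{CLLM10,MM10}.

\section{Sparsification}\label{sec:sparse}
Our main theorem is the following.
\begin{Thm}\label{thm:main}
There is an absolute constant $C$ with the following property.
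Let $G$ be a directed or undirected network with $k$ terminals,
let $\kappa:=\min\{\beta,\sigma\}$, and let $0<\epsilon\leq 1$.
Then $G$ has a sparsifier $H$ of quality $1+\epsilon$ and size at most
\[
N:=(2\kappa)^{(C/\epsilon)^{k^2}}.
\]
If $G$ is Eulerian or undirected, then so is $H$.
For rational data, $H$ can be computed deterministically in time polynomial in $N$ and the input length.
\end{Thm}
\begin{Cor}\label{cor:euler}
Every Eulerian or undirected network with $k$ terminals has a sparsifier
of the same kind, of quality $1+\epsilon$ and size at most $2^{(C/\epsilon)^{k^2}}$.
For fixed $k$ and $\epsilon$, it can be found in polynomial time.
\end{Cor}
We shall apply Theorem~\ref{thm:finite} to a net of weights.
Nets were combined with products of partitions in~\cite[Section~4]{AGK14}.
Here there is an additional difficulty:
the weights must have bounded ratio,
whereas the values $L(s,t)$ may lie on very different scales.
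Section~\ref{subsec:scales} shows that distant scales hardly interact when $\beta$ is bounded.
Section~\ref{subsec:proof} then proves the theorem.

\subsection{Separation of scales}\label{subsec:scales}
Put
\[
\delta:=\epsilon/10,\qquad \Lambda:=4kn^2\kappa/\delta^2 .
\]
Let $\Pi_0$ be the set of pairs with $L(s,t)=0$.
List the other pairs in nonincreasing order of $L$,
and cut the list wherever $L$ drops by a factor greater than $\Lambda$.
This yields classes $\Pi_1,\dots,\Pi_J$ with $J\leq n$.
Let $a_i$ and $b_i$ be the smallest and the largest value of $L$ on $\Pi_i$.
Then
\begin{equation}\label{eqn:gaps}
b_i\leq\Lambda^{n-1}a_i\quad(1\leq i\leq J),\qquad a_{i-1}>\Lambda b_i\quad(2\leq i\leq J).
\end{equation}
For a weight $\mu$, let $\mu_i$ agree with $\mu$ on $\Pi_i$ and vanish elsewhere.
\begin{Lem}\label{lem:scales}
Every weight $\mu$ satisfies $\sum_{i=1}^J h_G(\mu_i)\leq(1+2\delta)\,h_G(\mu)$.
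\end{Lem}
\begin{proof}
If $J=1$ or $h_G(\mu)=0$, this follows from monotonicity.
So let $J\geq 2$ and normalize $h_G(\mu)=1$.
Then $\sigma>\Lambda>\kappa$, and hence $\kappa=\beta$.
Let $d$ attain the minimum in (\ref{eqn:LPD}), so that $c\cdot d=1$.
Applying (\ref{eqn:weak}) to a maximum flow gives $L(s,t)d(s,t)\leq 1$ for every pair.
Consequently
\begin{equation}\label{eqn:round}
\mu(s,t)\leq d(s,t)\leq 1/a_i,\qquad d(t,s)\leq\beta/a_i\qquad((s,t)\in\Pi_i).
\end{equation}

We sort the edges by the length of a shortest round trip through a terminal.
For $e=xy$, let
\[
\tau(e):=\min_{u\in S}\{d(u,x)+d(x,y)+d(y,u)\}.
\]
Put $\eta:=\delta/n$, $r_0:=0$, and $r_i:=2\beta/(\eta a_i)$ for $1\leq i\leq J$.
Let $E_i$ be the set of edges $e$ for which $i$ is the smallest index in $\{1,\dots,J\}$ with $\tau(e)\leq r_i$.
These sets are disjoint.
Define lengths $\ell_i(e):=(\11_{E_i}(e)+\eta)\,d(e)$.
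We claim that, for $(s,t)\in\Pi_i$, every path $P$ from $s$ to $t$ satisfies
\begin{equation}\label{eqn:claim}
\ell_i(P)\geq\mu(s,t)-2kr_{i-1}.
\end{equation}

If $d(P)\geq 1/(\eta a_i)$, then $\ell_i(P)\geq\eta\,d(P)\geq 1/a_i\geq\mu(s,t)$.
So suppose that $d(P)<1/(\eta a_i)$.
Taking $u=s$ and using (\ref{eqn:round}), we get
$\tau(e)\leq d(P)+d(t,s)\leq r_i$ for every edge $e$ of $P$.
Thus every edge $e$ of $P$ outside $E_i$ has $\tau(e)\leq r_{i-1}$,
and there is no such edge if $i=1$.
Label each such edge by a terminal attaining $\tau(e)$.

Now walk along $P$ from $s$.
On reaching a labeled edge $xy$, with label $u$,
jump from $x$ to the head $y'$ of the last edge of $P$ labeled $u$.
We have $d(x,y')\leq d(x,u)+d(u,y')\leq 2r_{i-1}$.
Each label causes at most one jump, and all edges actually walked belong to $E_i$.
Hence $\mu(s,t)\leq d(s,t)\leq\ell_i(P)+2kr_{i-1}$, which proves (\ref{eqn:claim}).

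Take an optimal multiflow for $\mu_i$ that uses only pairs in $\Pi_i$.
The values of its paths sum to at most $|\Pi_i|b_i$.
So (\ref{eqn:weak}) and (\ref{eqn:claim}) give
\[
h_G(\mu_i)\leq c\cdot\ell_i+2kr_{i-1}|\Pi_i|b_i .
\]
The first terms sum to at most $1+J\eta\leq 1+\delta$.
By (\ref{eqn:gaps}) we have $r_{i-1}b_i\leq 2\beta/(\eta\Lambda)$.
So the second terms sum to at most $4kn\beta/(\eta\Lambda)=\delta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{subsec:proof}
{\bf I.} We choose the family ${\cal M}$.
Fix a class $\Pi_i$ with $i\geq 1$, and regard vectors in $\RR^{\Pi_i}$ as vanishing outside $\Pi_i$.
By (\ref{eqn:hL}), $\|\nu\|:=h_G(|\nu|)$ is a norm on $\RR^{\Pi_i}$.
Let ${\cal C}_i$ be the set of $\nu\in\RR^{\Pi_i}$ such that $\|\nu\|\leq 1+\delta$
and each entry $\nu(s,t)$, $(s,t)\in\Pi_i$, is a positive integer multiple of $\delta/(nL(s,t))$.
By (\ref{eqn:hL}), such an entry is at most $2/L(s,t)$.
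Hence $|{\cal C}_i|\leq(2n/\delta)^n$,
and every member of ${\cal C}_i$ has ratio at most $2nb_i/(\delta a_i)\leq\Lambda^n$.

Let ${\cal N}_i$ be a maximal subset of ${\cal C}_i$
whose members are at distance greater than $\delta$ from each other.
The balls of radius $\delta/2$ around them are disjoint
and lie in the ball of radius $1+3\delta/2$ around the origin.
Comparing volumes gives $|{\cal N}_i|\leq(3+2/\delta)^{|\Pi_i|}\leq(3/\delta)^{|\Pi_i|}$.

Let ${\cal M}$ consist of ${\cal N}_1\cup\dots\cup{\cal N}_J$,
together with $\11_{\Pi_0}$ if $\Pi_0\neq\emptyset$.
Then $|{\cal M}|\leq(3/\delta)^n+1$.
Let $H$ be the network given by Theorem~\ref{thm:finite} for ${\cal M}$, $\delta$ and $R=\Lambda^n$.
We have $\log_2(5k3^kR/\delta)=O(k^2\log(k/\epsilon))\log_2(2\kappa)$, and so
\[
\log_2|VH|= O\bigl(k^3\log(k/\epsilon)\bigr)\,(30/\epsilon)^{k^2-k}\log_2(2\kappa).
\]
This is at most $(C/\epsilon)^{k^2}\log_2(2\kappa)$ for a suitable absolute constant $C$.

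{\bf II.} We bound the quality.
Theorem~\ref{thm:finite}~(1) gives ${\cal D}(G)\subseteq{\cal D}(H)$,
so it remains to bound $h_H$ from above.
Fix $i\geq 1$, and let
\[
\theta:=\max\{h_H(\mu)\mid\mu\in\RR_+^{\Pi_i},\ h_G(\mu)\leq 1\}.
\]
Take $\mu$ attaining this maximum.
Round each entry $\mu(s,t)$, $(s,t)\in\Pi_i$, up to a positive multiple of $\delta/(nL(s,t))$,
and call the result $\mu'$.
Then $h_G(\mu'-\mu)\leq\delta$ by (\ref{eqn:hL}), and hence $\mu'\in{\cal C}_i$.
By maximality, some $\nu\in{\cal N}_i$ satisfies $h_G(|\mu'-\nu|)\leq\delta$.
Since $\mu\leq\nu+|\mu'-\nu|$, Theorem~\ref{thm:finite}~(2) yields
\[
\theta\leq h_H(\nu)+h_H(|\mu'-\nu|)\leq\frac{1+\delta}{1-\delta}+\delta\theta .
\]
Therefore $\theta\leq(1+\delta)/(1-\delta)^2$.

Next, $h_G(\11_{\Pi_0})=0$ implies $h_H(\11_{\Pi_0})=0$.
So $h_H(\mu_0)=0$ for every weight $\mu$.
By subadditivity and Lemma~\ref{lem:scales}, every weight $\mu$ satisfies
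\[
h_H(\mu)\leq\sum_{i=1}^J h_H(\mu_i)
\leq\frac{(1+\delta)(1+2\delta)}{(1-\delta)^2}\,h_G(\mu)
\leq(1+7\delta)\,h_G(\mu),
\]
where the last step uses $\delta\leq 1/10$.
Thus $H$ has quality $1+\epsilon$.

{\bf III.} We describe the algorithm.
The values $L(s,t)$ and $h_G(\nu)$, and the maps $\rho_\mu$, are computed by linear programming.
The set ${\cal C}_i$ is enumerated, and ${\cal N}_i$ is chosen greedily.
No integration is needed to find the distributions.
For a fixed $\mu$, the proof of Theorem~\ref{thm:finite} uses only
\begin{itemize}
\item for each node $x$, a distribution on the points of $I^S$ within $\ell_\infty$-distance $w$ of $\rho_\mu(x)$, and
\item for each edge $xy$, a coupling of the distributions of $x$ and $y$
with expected $D$-distance at most $D(\rho_\mu(x),\rho_\mu(y))$.
\end{itemize}
These requirements form a linear system in at most $|VG||I|^k+|EG||I|^{2k}$ variables,
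which is feasible by Lemma~\ref{lem:round}.
We solve it for each $\mu\in{\cal M}$ and form the capacities $c_H$.
Every step takes time polynomial in $N$ and the input length.
\qed

\section{Unbounded size}\label{sec:unbounded}
We now show that Corollary~\ref{cor:euler} fails for general directed networks,
and determine how badly it fails.
A {\em commodity graph} is a simple digraph $K$ on $S$ with at least one edge.
Let ${\cal D}_K(G)$ be the set of vectors in ${\cal D}(G)$ that vanish outside $EK$.
A {\em $K$-sparsifier} is defined like a sparsifier, with ${\cal D}_K$ in place of ${\cal D}$.
Let $q^*(K)$ be the infimum of all $q\geq 1$ for which there is a number $N$ such that
every directed network with terminal set $S$ has a $K$-sparsifier of quality $q$ and size at most $N$.

A {\em star} is a set of edges with a common tail or with a common head.
Let $\nu(K)$ be the smallest number of stars covering $EK$.
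By K\H{o}nig's theorem, it is also the largest number of edges of $K$
with pairwise distinct tails and pairwise distinct heads.
\begin{Thm}\label{thm:unbounded}
Let $K$ be a commodity graph on $k$ terminals.
\begin{itemize}
\item[{\rm (1)}] If $EK$ is a star, then $q^*(K)=1$.
Otherwise $\max\{2,\nu(K)/3\}\leq q^*(K)\leq\nu(K)$.
\item[{\rm (2)}] If $K$ is complete, then $\max\{2,\lfloor k/2\rfloor\}\leq q^*(K)\leq k$.
\item[{\rm (3)}] For every integer $m\geq 2$ there is a network with two terminals and $\beta=\sigma=m$
such that every sparsifier of quality $q$ has at least $(2-q)m/4$ nodes.
\end{itemize}
\end{Thm}
Thus, for fixed $k$ and $\epsilon<1$,
the polynomial dependence on $\kappa$ in Theorem~\ref{thm:main} is necessary.
All lower bounds come from the next proposition.
Its proof forces one commodity to cross a minimum cut of another many times,
an idea that Krauthgamer and Mosenzon~\cite{KM23} used for exact undirected sparsifiers.
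\begin{Prop}\label{prop:lower}
Let $r,m\geq 2$ be integers, and let $s_1t_1,\dots,s_rt_r$ be edges of $K$.
Suppose that they are pairwise node-disjoint, or that $r=2$, $s_1\neq s_2$ and $t_1\neq t_2$.
Then there is a network $G$ with $L(s_i,t_i)=m^{r-i}$ for $i=1,\dots,r$
such that every $K$-sparsifier of size $N$ has quality at least $r(1-2N/m)$.
\end{Prop}

\paragraph{Proof of Theorem~\ref{thm:unbounded}.}
We assume Proposition~\ref{prop:lower} for the moment.
For the upper bounds we use the contraction of~\cite{HKNR98}.
For each nonempty $A\subsetneq S$, fix a set $X_A\subseteq VG$ with $X_A\cap S=A$
whose leaving capacity $g(A)$ is minimum.
Identify two nodes if they lie in the same sets $X_A$.
The resulting network $H$ has at most $2^{2^k}$ nodes and the same values $g(A)$,
and ${\cal D}(G)\subseteq{\cal D}(H)$.
By the max-flow min-cut theorem, a demand vector supported on a star is feasible
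if and only if the demand leaving each $A$ is at most $g(A)$.
So it is feasible in $H$ if and only if it is feasible in $G$.
Every vector in ${\cal D}_K(H)$ is a sum of $\nu(K)$ vectors in ${\cal D}_K(H)$, each supported on a star.
Hence ${\cal D}_K(H)\subseteq\nu(K){\cal D}_K(G)$, and $q^*(K)\leq\nu(K)\leq k$.

For the lower bounds, let $m\to\infty$ in Proposition~\ref{prop:lower}.
If $EK$ is not a star, then $\nu(K)\geq 2$, and the case $r=2$ gives $q^*(K)\geq 2$.
A set of $\nu(K)$ edges with distinct tails and distinct heads
forms node-disjoint paths and cycles,
so it contains at least $\nu(K)/3$ pairwise node-disjoint edges.
A complete $K$ contains $\lfloor k/2\rfloor$ such edges.
This proves (1) and (2).
For (3), take $S=\{s,t\}$, $r=2$, $s_1t_1=st$ and $s_2t_2=ts$.
\qed

\paragraph{Proof of Proposition~\ref{prop:lower}.}
Let $M:=m^{r-1}$ and $L_i:=m^{r-i}$.
Start with a directed path $(u_1,v_1,u_2,v_2,\dots,u_M,v_M)$ on new nodes,
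and call the $M$ edges $u_jv_j$ {\em marked}.
For each $i$, divide $\{1,\dots,M\}$ into $L_i$ intervals of $m^{i-1}$ consecutive integers.
For each such interval $[j,j']$, add edges $s_iu_j$ and $v_{j'}t_i$.
All capacities are $1$, and the remaining terminals are isolated.
The intervals give $L_i$ edge-disjoint paths from $s_i$ to $t_i$.

We claim that every path from $s_i$ to $t_i$ contains at least $m^{i-1}$ marked edges.
Suppose first that the pairs are node-disjoint.
Then no terminal has both entering and leaving edges.
So the path joins the long path at the start of one of the intervals for $i$,
and stays on it until the end of that interval or of a later one.
Now consider the other case, in which $r=2$.
The claim for $i=1$ holds because every path between terminals contains a marked edge.
A terminal with both entering and leaving edges must be $s_2$ or $t_2$.
So a path from $s_2$ to $t_2$ has no terminal in its interior.
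It begins with $s_2u_1$ and ends with $v_Mt_2$, and thus contains all $M=m$ marked edges.

By the claim and (\ref{eqn:weak}),
\begin{equation}\label{eqn:budget}
\sum_{i=1}^r m^{i-1}x(s_i,t_i)\leq M\qquad(x\in{\cal D}(G)).
\end{equation}
In particular $L(s_i,t_i)=L_i$.

Let $H$ be a $K$-sparsifier of quality $q$ and size $N$.
We may assume that $2N<m$.
In $H$, each commodity $i$ can by itself send $L_i$ units.
We route $(1-2N/m)L_i$ units of every commodity simultaneously,
in the order $i=r,r-1,\dots,1$.
Suppose that the commodities $j>i$ have been routed.
A path in $H$ has fewer than $N$ edges,
so the sum of their loads over all edges of $H$ is at most
\[
N\sum_{j>i}L_j\leq 2NL_i/m .
\]
Hence every cut separating $s_i$ from $t_i$ still has unused capacity at least $(1-2N/m)L_i$,
and commodity $i$ can be routed as required.
The resulting demand vector lies in ${\cal D}_K(H)\subseteq q\,{\cal D}_K(G)$.
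Since $m^{i-1}L_i=M$ for every $i$, (\ref{eqn:budget}) gives $r(1-2N/m)\leq q$.
\qed

\medskip
Finally, the Eulerian condition in Corollary~\ref{cor:euler} is needed at the terminals as well.
Add to the above network one terminal having only leaving edges and one having only entering edges,
and use these edges to balance all non-terminal nodes.
The network becomes inner Eulerian in the sense of~\cite{HK11}.
No new path between the old terminals appears, so the lower bound persists.

\end{document}
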